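\documentclass{article}
\usepackage{amssymb, amsthm, amscd, amsmath}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sk}{Sk}
\newcommand{\Gor}{\mathrm{Gor}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\hq}{/\!\!/}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
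\newenvironment{pf}{\noindent {\bf Proof:}}{\hfill $\blacksquare$ \medskip}

\title{Gorenstein points in three-space and Bott periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the topology, in a range of degrees that grows with $n$, of the Gorenstein locus of the Hilbert scheme of $n$ points in $\CC^3$. Our main result says that the space of oriented Gorenstein subschemes has the integral homology of $BO$ in this range, and that the isomorphism is induced by the tautological orthogonal bundle. For the Gorenstein locus itself we prove stability of homology and of homotopy groups, identify the limit as an explicit six-fold loop space, and compute all of the stable Betti numbers. The stable rational cohomology is not concentrated in even degrees. The proofs combine a scanning argument with a parametrization of oriented Gorenstein ideals by pure spinors.
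\end{abstract}

\tableofcontents

\section{Introduction}

The Hilbert scheme of points on a smooth surface is smooth \cite{fog}, and its topology is well understood. For the affine plane, the cell decomposition of Ellingsrud and Str{\o}mme \cite{es} shows that the Betti numbers converge to those of $BU$ as the number of points grows. In dimension three the Hilbert scheme is singular and eventually reducible \cite{iar}, and basic questions about it are open \cite{jel}. It does contain a large smooth open subset, the locus of Gorenstein subschemes, and one may ask what happens to the topology of this manifold as the number of points grows. The cell decomposition is of no direct help, because a torus limit of Gorenstein schemes is usually not Gorenstein.

In this article, we answer this question for affine three-space. The answer is governed by real Bott periodicity. We work over $\CC$, and homology has integer coefficients unless we say otherwise.

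\subsection*{The Gorenstein locus}

Let $Z\subset \AAA^3$ be a subscheme of length $n$. Its dualizing module is
\begin{equation}\label{omega}
\omega_Z=\Hom_\CC(\OO_Z,\CC)\cong \Ext^3(\OO_Z,\OO_{\AAA^3}).
\end{equation}
The isomorphism uses the standard volume form, and is compatible with flat families. An \emph{orientation} of $Z$ is a generator $o$ of $\omega_Z$, and $Z$ is Gorenstein exactly when it has one. We write
$$
\Gor_n\subset \Hilb^n(\AAA^3)
$$
for the Gorenstein locus. It is smooth and irreducible of dimension $3n$; see \cite{kle} and \cite{jrs}.

The pairs $(Z,o)$ form an open subset $\Gor_n^{\ori}$ of a rank $n$ vector bundle over $\Gor_n$. The tautological bundle $V$ on $\Gor_n^{\ori}$, with fibre $\OO_Z$, carries the non-degenerate symmetric form $(a,b)\mapsto o(ab)$. Its stable class is a map
$$
\tau_n:\Gor_n^{\ori}\to BO.
$$

\subsection*{Hilbert schemes and $K$-theory}

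Maps of this kind have been studied when the ambient dimension is large. Hoyois, Jelisiejew, Nardin, Totaro and Yakerson \cite{hjnty} prove that $\Hilb^n(\AAA^\infty)$ has the $\AAA^1$-homotopy type of $BGL_{n-1}$. Hoyois, Jelisiejew, Nardin and Yakerson \cite{hjny} prove that oriented Gorenstein schemes, of unrestricted embedding dimension, give a motivic model for hermitian $K$-theory. The latter result is the closest predecessor of our first theorem.

The stability theorems of \cite{hjnty}, and the motivic limits of \cite{gmmr}, fix the number of points and let the dimension grow. We fix the dimension to be three and let the number of points grow. We are not aware of an earlier computation of the topology of $\Gor_n$ or $\Gor_n^{\ori}$ in this limit.

\subsection*{Pure spinors}

Let $F=\CC^r$, with $r\geq 3$ odd, and put $\Lambda^j=\Lambda^jF^*$. An odd \emph{pure spinor} is an element of the exterior algebra of the form
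\begin{equation}\label{pure}
\xi=e^{\beta}\wedge \ell_1\wedge\cdots\wedge\ell_k,
\end{equation}
where $\beta\in\Lambda^2$, the number $k$ is odd, and the $\ell_i\in\Lambda^1$ are linearly independent. These form a complex manifold $S_r$. We write $\xi=\xi_1+\xi_3+\cdots$ for the decomposition by degree, and let $\CC^*$ act by
$$
\lambda\cdot\xi=\xi_1+\lambda\xi_3+\lambda^2\xi_5+\cdots.
$$
Let $S$ be the union of $S_3\subset S_5\subset\cdots$, based at the first basis vector of $\Lambda^1$. The base point is fixed, so we may form the reduced Borel construction
$$
Y=(E\CC^*\times_{\CC^*}S)\,/\,B\CC^*.
$$

\subsection*{Main results}

Put $\rho(n)=\frac25 n^{2/9}-1$.

\begin{theorem}\label{mainor}
The map $\tau_n$ induces an isomorphism
$$
H_i(\Gor_n^{\ori})\cong H_i(BO)
$$
for all $i\leq\rho(n)$.
\end{theorem}

\begin{theorem}\label{mainun}
There is a map from $\Gor_n$ to a component of $\Omega^6Y$ which induces isomorphisms on $H_i$ and on $\pi_i$ for all $i\leq\rho(n)$. Let $Q(t)=\prod_{k\geq1}(1+t^{4k+1})$, and define integers $a_d$ by
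$$
\prod_{d \text{ odd}}(1+t^d)^{a_d}\prod_{d\text{ even}}(1-t^d)^{-a_d}=\frac{(1-t^2)\,Q(t)}{1-t^2\,Q(t)}.
$$
In degrees at most $\rho(n)$, the ring $H^*(\Gor_n;\QQ)$ agrees with the free graded-commutative algebra that has $a_{i+5}$ generators in each degree $i\geq1$.
\end{theorem}

The stable Poincar\'e series of $\Gor_n$ therefore begins
$$
1+t^2+3t^4+5t^6+11t^8+t^9+18t^{10}+3t^{11}+\cdots.
$$
In contrast with the case of the plane, there is cohomology in odd degrees, and even $H^4$ is not generated by the Chern classes of the tautological bundle.

The article is arranged as follows. In section 2, we parametrize oriented Gorenstein ideals by pure spinors, and bound the dimension of the punctual locus.

In section 3, we prove homological stability.

In section 4, we introduce sheaves of germs of subschemes, together with their homotopy types.

In section 5, we show that the stable homology is that of the six-fold loop space of the sheaf of germs at the origin.

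In section 6, we compute the homotopy type of that sheaf and prove theorems \ref{mainor} and \ref{mainun}.

\begin{remark}
The overall strategy, stability followed by scanning, is Segal's \cite{seg1, seg2}, and the use of sheaves in such arguments follows \cite{gmtw}. Stability proofs by stratification, like the one in section 3, appear in \cite{bhmm} and \cite{kmt}. The relation between Gorenstein ideals of codimension three and isotropic subspaces is due to Eisenbud, Popescu and Walter \cite{epw}; see \cite{gnw} for its extension to licci ideals. We do not expect the range $\rho(n)$ to be optimal, and we do not treat threefolds other than $\AAA^3$.
\end{remark}

\section{Pfaffians and pure spinors}

In this section, we collect the commutative algebra that we need.

\subsection*{Pfaffian ideals}

Let $r=2m+1\geq 3$. For a skew $r\times r$ matrix $\phi$, let $\Pf(\phi)$ be the vector of its $2m\times2m$ Pfaffians, signed so that $\phi\Pf(\phi)=0$.

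\begin{theorem}[Buchsbaum--Eisenbud \cite{be}]\label{be}
Let $R$ be a regular local ring.
\begin{enumerate}
\item Suppose that $f=\Pf(\phi)$ generates a proper ideal $I$ of codimension at least three. Then $R/I$ is Gorenstein of codimension three, and has the free resolution
$$
0\to R\xrightarrow{f}R^r\xrightarrow{\phi}R^r\xrightarrow{f}R.
$$
\item Every Gorenstein ideal of codimension three is minimally generated by $\Pf(\phi)$, for some skew matrix $\phi$ of odd size with entries in the maximal ideal.
\end{enumerate}
\end{theorem}

We use the following standard facts about pure spinors \cite{che}. The space $F\oplus F^*$ acts on $\Lambda^\bullet$ by contraction $\iota$ and exterior multiplication. The annihilator $L_\xi$ of $\xi\in S_r$ is a maximal isotropic subspace, and $\xi\mapsto L_\xi$ exhibits $S_r$ as a $\CC^*$-bundle over $SO(2r)/U(r)$, homotopy equivalent to $Spin(2r)/SU(r)$. The open set $\{\xi_r\neq0\}$ has coordinates $(u,\phi)\in\CC^*\times\Lambda^2F$. With suitable sign conventions, on this chart
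\begin{equation}\label{chart}
\xi=u\exp(\iota_\phi)\,\mathrm{vol},\qquad \xi_1=u\Pf(\phi),\qquad L_\xi=\{\phi(\ell)+\ell:\ell\in F^*\}.
\end{equation}

Some further properties can be read off from equation~\ref{pure}. The manifold $S_r$ is preserved by $GL(F)$, by $\CC^*$, and by multiplication by $e^\beta$ for $\beta\in\Lambda^2$. Multiplication by $e^\beta$ does not change $\xi_1$, and since $r-k$ is even, it can be used to move any given point into the chart. Finally, $\xi_1\wedge\xi=0$ for all $\xi\in S_r$.

\subsection*{Orientations}

Let $R$ be a ring of convergent power series. An \emph{$R$-point} of $S_r$ is a germ of a holomorphic map to $S_r$. Let $f\in\Lambda^1\otimes R$, and suppose that its entries generate an ideal $I$ which is either $R$ or of codimension at least three. Write $H^j(f)$ for the cohomology of the Koszul complex $(\Lambda^\bullet\otimes R,f\wedge)$.

A comparison map from the homological Koszul complex to a free resolution of $R/I$ induces a canonical isomorphism
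\begin{equation}\label{koszul}
\Ext^3_R(R/I,R)\cong H^3(f).
\end{equation}
Indeed, the homology of its cone is killed by $I$ and lies in degrees at least two. Hence the dual of the cone has no cohomology in degrees at most four.

\begin{prop}\label{spinor}
Let $f$ and $I$ be as above.
\begin{enumerate}
\item If $\xi$ is an $R$-point of $S_r$ with $\xi_1=f$, then $R/I$ is zero or Gorenstein of codimension three, and the class of $\xi_3$ generates $H^3(f)$.
\item Suppose that $R/I$ is zero or Gorenstein of codimension three, and let $\eta$ be a cocycle whose class generates $H^3(f)$. Then there is a unique $R$-point $\xi$ of $S_r$ with $\xi_1=f$ and $\xi_3=\eta$.
\end{enumerate}
\end{prop}

\begin{pf}
For the first statement, we may assume $I\neq R$. Multiplication by $e^\beta$ changes $\xi_3$ by the coboundary $f\wedge\beta$, so we may assume that $\xi$ lies in the chart of equation~\ref{chart}. Then theorem~\ref{be} applies to $I$. Consider the diagram
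$$
\begin{CD}
R @>f>> F^*\otimes R @>\phi>> F\otimes R @>f>> R\\
@| @| @VV{v\mapsto\iota_v\xi_3}V @VV{\xi_3}V\\
R @>f\wedge>> \Lambda^1\otimes R @>f\wedge>> \Lambda^2\otimes R @>f\wedge>> \Lambda^3\otimes R.
\end{CD}
$$
The middle square commutes by the degree two part of the equation $\iota_{\phi(\ell)}\xi+\ell\wedge\xi=0$. The right square commutes because $\iota_v(f\wedge\xi_3)=0$. The top row is dual to a resolution of $R/I$, so the diagram computes the isomorphism of equation~\ref{koszul}. It sends a generator of $\Ext^3_R(R/I,R)$ to the class of $\xi_3$.

We turn to the second statement. At a point where $f\neq0$, a pure spinor with $\xi_1=f$ has the form $f\wedge e^\beta$, and this is determined by $f$ and $f\wedge\beta$. Such points are dense, which proves uniqueness. If $I=R$, then $\eta=f\wedge\beta$ for some $\beta\in\Lambda^2\otimes R$, and we take $\xi=f\wedge e^\beta$.

Suppose that $I\neq R$. Take a matrix as in the second part of theorem~\ref{be}, and add invertible $2\times2$ blocks until it has size $r$. Any two generating $r$-tuples of $I$ differ by an element of $GL_r(R)$. Equation~\ref{chart} therefore gives an $R$-point $\xi'$ with $\xi_1'=f$. By the first statement, $\eta=\lambda\xi_3'+f\wedge\beta$ for a unit $\lambda\in R$ and some $\beta\in\Lambda^2\otimes R$. We take $\xi=e^\beta\wedge(\lambda\cdot\xi')$.
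\end{pf}

\subsection*{Codimension estimates}

Let $\Sk_D$ be the vector space of skew $r\times r$ matrices whose entries are polynomials in $x,y,z$ of degree at most $D$. The \emph{colength} of such a matrix is the colength of its Pfaffian ideal $I$ in the local ring at the origin; it may be infinite. Let $\mm$ be the maximal ideal. The colength is at least $n$ if and only if that of $I+\mm^n$ is. Hence
$$
\Sigma_n=\{\phi\in\Sk_D:\phi\text{ has colength at least }n\}
$$
is a Zariski closed cone.

\begin{lemma}\label{cone}
If $\Sigma_n$ has an irreducible component of codimension $\delta<D$, then $n\leq m^3(\delta+1)^3$.
\end{lemma}

\begin{pf}
Skew matrices of corank at least three form a cone of codimension three. So there is a skew matrix $\psi$ of linear forms whose Pfaffians vanish only at the origin. Put $\psi_j=\psi(x^j,y^j,z^j)$. The Pfaffian ideal of $\psi_j$ contains a regular sequence of three forms of degree $mj$, so $\psi_j$ has colength at most $(mj)^3$.

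The given component is a cone, so it contains a non-zero linear combination $\phi$ of $\psi_1,\dots,\psi_{\delta+1}$. Let $\psi_j$ be the first of these to appear in $\phi$. The ideal of lowest order terms of the Pfaffian ideal of $\phi$ contains the Pfaffians of $\psi_j$. Therefore $n\leq(mj)^3$.
\end{pf}

This is an effective form, for Pfaffians, of Tougeron's principle that non-finite germs have infinite codimension \cite{tou}.

\begin{lemma}\label{punctual}
Let $\delta_n$ be the codimension in $\Gor_n$ of the locus of subschemes supported at the origin. Then $\delta_1=3$, and for $n\geq2$,
$$
\delta_n-3\geq\tfrac15 n^{2/9}.
$$
\end{lemma}

\begin{pf}
The first claim is clear. Let $P$ be a component of the locus, of codimension $\delta=\delta_n$. Choose $Z\in P$ lying on no other component, and such that the minimal number $r=2m+1$ of generators of the ideal at the origin is constant on $P$ near $Z$. Write the ideal of $Z$ as the Pfaffian ideal of an $r\times r$ matrix $\phi$. Fix $D>\max(n,\delta)$. By Nakayama's lemma, we may truncate $\phi$ so that it lies in $\Sk_D$.

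By theorem~\ref{be}, the universal Pfaffian ideal defines a Cohen--Macaulay germ at $(\phi,0)\in\Sk_D\times\CC^3$. It is finite over $(\Sk_D,\phi)$ and of the same dimension, hence flat. We obtain a germ of a holomorphic map
$$
h:(\Sk_D,\phi)\to(\Gor_n,Z)
$$
with $h^{-1}(P)=\Sigma_n$. Since $\Gor_n$ is smooth, the components of $\Sigma_n$ through $\phi$ have codimension at most $\delta$.

If $\phi'\in\Sigma_n$ is near $\phi$, then its ideal needs $r$ generators, so the relation $\phi'\Pf(\phi')=0$ forces $\phi'(0)=0$. Thus $\delta\geq m(2m+1)$. Lemma~\ref{cone} now gives
$$
n\leq m^3(\delta+1)^3\leq(\delta+1)^{9/2}.
$$
For $n\geq2$, the translates of $P$ form a proper closed subset of $\Gor_n$. Hence $\delta\geq4$, and $\delta+1\leq5(\delta-3)$.
\end{pf}

\section{Homological stability}

From now on, $X_n$ denotes either $\Gor_n$ or $\Gor_n^{\ori}$, and $P_n\subset X_n$ is the locus supported at the origin. Forgetting the orientation is a smooth surjection, so $P_n$ has codimension $\delta_n$ in both cases. Let $x_1,\dots,x_6$ be real linear coordinates on $\CC^3$.

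Let $X_n^-\subset X_n$ be the open set of subschemes supported in $\{x_1<0\}$. Translation shows that the inclusion is a homotopy equivalence. Fix a contractible open set $W\subset X_1$ lying over $\{x_1>0\}$. Disjoint union is an open embedding $X_n^-\times W\subset X_{n+1}$, and this defines the \emph{stabilization map} $X_n\to X_{n+1}$ up to homotopy. Let $X_\infty$ be the telescope of these maps.

We will reduce to the following theorem about unordered configuration spaces, which goes back to McDuff and Segal.

\begin{theorem}[\cite{rw}]\label{conf}
Let $M$ be the interior of a compact connected manifold of dimension at least two with non-empty boundary. Let $C_a$ be the space of configurations of $a$ points of $M$ with labels in a fixed path-connected space. Adding a point near the boundary induces an isomorphism $H_i(C_a)\cong H_i(C_{a+1})$ for $2i\leq a$.
\end{theorem}

\begin{prop}\label{stability}
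For $n\geq 1$ we have $H_i(X_{n+1},X_n)=0$ for $i\leq\rho(n)+1$. In particular, $H_i(X_n)\cong H_i(X_\infty)$ for $i\leq\rho(n)$.
\end{prop}

\begin{pf}
Let $N$ be the complement of $X_n^-\times W$ in $X_{n+1}$, and let $d$ be the real dimension of $X_{n+1}$. By duality,
$$
H_i(X_{n+1},X_n^-\times W)\cong H_c^{d-i}(N).
$$
Every subscheme is the disjoint union of its reduced points and its \emph{fat part}. Stratify $X_{n+1}$ by the length $j$ of the fat part, and then by the number of points in its support. It suffices to prove that $H_c^{d-i}(N\cap T)=0$ for every stratum $T$.

Taking the fat part gives a map $T\to B$, where $B\subset X_j$ is locally closed. By lemma~\ref{punctual} and the subadditivity of $j\mapsto j^{2/9}$, the complex codimension of $B$ is at least $\frac15j^{2/9}$. A fibre $\Phi$ is the configuration space of $a=n+1-j$ points in the complement of a finite subset of $\CC^3$. In the oriented case the points carry labels in $\CC^*$.

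Let $B^-=B\cap X_j^-$. The part of $T$ over $B\setminus B^-$ is contained in $N$. By translation in the direction of $x_1$, it is the product of $[0,\infty)$ with another space. It therefore has no compactly supported cohomology.

Over a point of $B^-$, let $\Phi^-=\Phi\setminus N$. If $a\geq1$, the inclusion $\Phi^-\subset\Phi$ is a model for the map of theorem~\ref{conf}. So
$$
H_c^{\dim_\RR\Phi-l}(\Phi\cap N)\cong H_l(\Phi,\Phi^-)=0\qquad\text{for }l<a/2,
$$
and for $a=0$ this is trivially true. Compactly supported cohomology of any sheaf on $B^-$ vanishes above the real dimension of $B$. The Leray spectral sequence now shows that $H_c^{d-i}(N\cap T)=0$ whenever
$$
i<\tfrac25j^{2/9}+\tfrac a2.
$$
The right hand side is at least $\frac25(j^{2/9}+a^{2/9})\geq\frac25(n+1)^{2/9}>\rho(n)+1$.
\end{pf}

\section{Sheaves of germs}

Scanning requires spaces of subschemes whose points are allowed to disappear. We construct them as sheaves on real-analytic manifolds. This lets us use real translations in section 5, and noetherian local rings in section 6.

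\subsection*{Categorical constructions}

A \emph{sheaf} is a hypercomplete sheaf of spaces on the site of real-analytic manifolds and open covers. Apart from some homotopy colimits, our examples are all sheaves of sets. A map of sheaves is an equivalence if it is one on the stalk at each pointed manifold $(T,t)$.

Taking the homotopy type of a manifold satisfies descent for hypercovers \cite{di}. It therefore extends to a functor $\FF\mapsto|\FF|$ from sheaves to spaces that preserves homotopy colimits \cite{dhi}. This functor preserves finite products, since it does so on manifolds and products commute with colimits in each variable. In particular, a map $\FF\times\RR\to\FF'$ gives a homotopy. We call a map of sheaves a \emph{weak equivalence} if it becomes one after applying $|\cdot|$.

\begin{lemma}\label{choices}
Let $\EE\to\FF$ be a map of sheaves of sets that is surjective on stalks. Suppose that the two projections $\EE\times_\FF\EE\to\EE$ are joined by a finite chain of homotopies over $\FF$. Then $\EE\to\FF$ is a weak equivalence.
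\end{lemma}

\begin{pf}
Let $\EE_\bullet$ be the \v{C}ech nerve. Its homotopy colimit is $\FF$, and that of $\EE\times_\FF\EE_\bullet$ is $\EE$. Each projection $\EE\times_\FF\EE_p\to\EE_p$ has a section given by a diagonal. The hypothesis makes this section a homotopy inverse.
\end{pf}

The hypothesis holds when the fibres are naturally convex, since we may then join $e$ to $e'$ by $\cos^2(s)\,e+\sin^2(s)\,e'$.

For a monoid $\Gamma$ acting on $M$ on the right, $M\hq\Gamma$ denotes the bar construction. We use the group completion theorem in the following form.

\begin{theorem}[\cite{ms}; see also \cite{erw}]\label{completion}
Let a monoid $\Gamma$ in spaces act on a space $M$. If each point of $\Gamma$ acts by a weak equivalence, then the natural map from $M$ to the homotopy fibre of $M\hq\Gamma\to B\Gamma$ is a weak equivalence. The same statement holds for homology equivalences.
\end{theorem}

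\subsection*{Germs along a closed set}

Regard $X=\coprod_{n\geq0}X_n$ as a sheaf. An element $Z$ of its stalk at $(T,t)$ is a germ of a family of subschemes. It splits uniquely as a disjoint union of germs of families, one for each point in the support of $Z_t$. For a closed set $C\subset\CC^3$, the \emph{$C$-part} of $Z$ is the union of the pieces that belong to points of $C$.

\begin{definition}
The sheaf $\Psi_C$ is the quotient of $X$ in which two germs are identified when they have the same $C$-part. It is pointed by the empty subscheme.
\end{definition}

Since $C$ is closed, two families with the same $C$-part at $t$ have the same $C$-part at all nearby parameters. The stalk of $\Psi_C$ at $(T,t)$ is therefore the set of germs of families $Z$ such that $Z_t$ is supported on $C$.

We write $\Psi_k$ for the sheaf attached to
$$
C_k=\{x_1=\cdots=x_k=0\}.
$$
Thus $\Psi_0=X$, and $\Psi=\Psi_6$ is the sheaf of germs at the origin. For $k\geq1$ the space $|\Psi_k|$ is connected, because $X\to\Psi_k$ is surjective on stalks and each of the connected spaces $X_n$ contains a subscheme disjoint from $C_k$.

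Let $\Psi_{\leq n}\subset\Psi$ be the subsheaf on which the length at the origin is at most $n$. Then $\Psi_{\leq0}$ is a point and $\Psi=\bigcup_n\Psi_{\leq n}$.

\begin{lemma}\label{cells}
For $n\geq1$, the following square is a homotopy pushout:
$$
\begin{CD}
X_n\setminus P_n @>>> X_n\\
@VVV @VVV\\
\Psi_{\leq n-1} @>>> \Psi_{\leq n}.
\end{CD}
$$
Consequently, $|\Psi|$ is $5$-connected.
\end{lemma}

\begin{pf}
On stalks, the horizontal maps are injective. In both rows, the complement of the image is the set of germs of families $Z$ with $Z_t\in P_n$. This proves the first claim. The second follows because $P_n$ has complex codimension at least three in the manifold $X_n$.
\end{pf}

\section{The scanning map}

In this section, we pass from $\Psi_0$ to $\Psi_6$ one real direction at a time. We move subschemes only by translations, since general diffeomorphisms do not act on the Hilbert scheme.

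Fix $0\leq k<6$. Write $x=x_{k+1}$, and let $e$ be the corresponding basis vector. Put $C^+=C_k\cap\{x\geq0\}$. Let
$$
E\subset\RR_{>0}\times\Psi_{C^+}
$$
be the subsheaf of pairs $(a,Z)$ such that $Z$ is supported in $\{x<a\}$. Let $M\subset E$ be the subsheaf where $Z$ is supported in $\{0<x<a\}$. It is also a subsheaf of $\RR_{>0}\times\Psi_k$. The formula
$$
(a,Z)\cdot(b,Z')=\big(a+b,\;Z\sqcup(Z'+ae)\big)
$$
makes $\Gamma=M\sqcup\{1\}$ into a monoid, which acts on the right on $E$ and on $M$. Taking the $C_{k+1}$-part gives a $\Gamma$-invariant map $p:E\to\Psi_{k+1}$. Its fibre over the base point is $M$.

\begin{lemma}\label{EM}
The space $|E|$ is contractible, and $M\to\Psi_k$ is a weak equivalence.
\end{lemma}

\begin{pf}
Let $h_s(a,Z)=(a,Z-s^2ae)$ for $s\in\RR$. This is well defined on $E$, because a point outside $C^+$ stays outside $C^+$ when it is translated in the direction $-e$. The map $h_0$ is the identity, and $h_1$ factors through $\RR_{>0}\times\{\emptyset\}$. Hence $|E|$ is contractible.

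Let $M'$ be the sheaf of triples $(a_0,a_1,Z)$, where $a_0<a_1$ and $Z\in\Psi_k$ is supported in $\{a_0<x<a_1\}$. Translation gives $M'\cong\RR\times M$, so the inclusion of $M$ as $\{a_0=0\}$ is a weak equivalence. The map $M'\to\Psi_k$ is surjective on stalks and has convex fibres, so lemma~\ref{choices} applies.
\end{pf}

\begin{lemma}\label{bar}
The map $p$ induces equivalences $E\hq\Gamma\simeq\Psi_{k+1}$ and $M\hq\Gamma\simeq *$.
\end{lemma}

\begin{pf}
We work in the stalk at $(T,t)$. There is at most one element of $\Gamma$ that carries one given element of $E$ to another. Hence $E\hq\Gamma$ is the nerve of a partially ordered set, which is the disjoint union of the fibres of $p$.

Let $Z_0$ be a germ of a family whose fibre at $t$ is supported on $C_{k+1}$. For each constant $\epsilon>0$, the pair $(\epsilon,Z_0)$ lies in $p^{-1}(Z_0)$. Let $(a,Z)$ be any element of $p^{-1}(Z_0)$, and write $Z=Z_0\sqcup Z'$. For all sufficiently small $\epsilon$,
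$$
(a,Z)=(\epsilon,Z_0)\cdot(a-\epsilon,\,Z'-\epsilon e).
$$
Thus $p^{-1}(Z_0)$ is non-empty and each of its finite subsets has a lower bound. Its nerve is contractible. The case $Z_0=\emptyset$ gives the statement about $M$.
\end{pf}

Together, these lemmas give $B|\Gamma|\simeq|E\hq\Gamma|\simeq|\Psi_{k+1}|$. The homotopy fibre of $|M|\hq|\Gamma|\to B|\Gamma|$ is then $\Omega|\Psi_{k+1}|$, and we obtain a map
\begin{equation}\label{onestep}
|\Psi_k|\simeq|M|\to\Omega|\Psi_{k+1}|.
\end{equation}
This map is computed by the contraction of $E$. That is, it sends $(a,Z)$ to the loop $s\mapsto p\,h_s(a,Z)$, $0\leq s\leq1$, which slides $Z$ across $C_{k+1}$. The composite of the six maps is the \emph{scanning map}
$$
\sigma_n:X_n\to\Omega^6|\Psi|.
$$
Its adjoint sends $(Z,v)$ to the germ of $Z-v$ at the origin. This germ is the base point when $v$ is outside the support of $Z$.

\begin{prop}\label{scan}
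The map $\sigma_n$ extends to a homology equivalence from $X_\infty$ to a component of $\Omega^6|\Psi|$.
\end{prop}

\begin{pf}
First suppose that $k\geq1$. Then $|M|$ is connected. The element $(1,\emptyset)$ acts on $M$ by $(a,Z)\mapsto(a+1,Z)$, which is homotopic to the identity. So every point of $|\Gamma|$ acts by a weak equivalence. By theorem~\ref{completion}, the map in equation~\ref{onestep} is a weak equivalence.

Now suppose that $k=0$, so that $|M|\simeq\coprod X_n$. Choose a point $\mu$ of $M$ whose subscheme has length one. Left and right multiplication by $\mu$ are both homotopic to the stabilization map, as the new point can be moved around a large sphere. Let $M_\infty\simeq\ZZ\times X_\infty$ be the telescope of left multiplication by $\mu$. It carries a right action of $|\Gamma|$, and $\mu$ acts invertibly on its homology. Each $X_n$ is connected, so every point of $|\Gamma|$ acts invertibly on its homology.

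The space $M_\infty\hq|\Gamma|$ is a telescope of contractible spaces. Theorem~\ref{completion} therefore gives a homology equivalence $M_\infty\to\Omega|\Psi_1|$ that extends the map in equation~\ref{onestep}. We restrict it to the component containing $X_n$, and apply the first paragraph five times.
\end{pf}

\section{Germs at the origin and the main theorems}

We write $\Psi^{\ori}$ and $\Psi^{\un}$ for the oriented and unoriented versions of $\Psi$.

\subsection*{Oriented germs}

Let $\mathcal R$ be the sheaf of germs along $T\times\{0\}$ of complex-valued real-analytic functions on $T\times\CC^3$ that are holomorphic in the second factor. Its stalks are the rings $R=\CC\{t,x,y,z\}$, where $t$ now stands for a system of coordinates on $T$.

A real-analytic germ of a map to $X_n$ is the same thing as a holomorphic germ in the variables $t$. So an element of the stalk of $\Psi^{\ori}$ is a pair $(I,o)$, where $R/I$ is finite and free over $\CC\{t\}$ with Gorenstein or empty fibre, and $o$ generates $\Ext^3_R(R/I,R)$. Equivalently, $R/I$ is finite over $\CC\{t\}$, and is either zero or Gorenstein of codimension three.

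Let $\GG_r$ be the sheaf of $\mathcal R$-points $\xi$ of $S_r$ such that, at each parameter value, the entries of $\xi_1$ generate an ideal of finite colength in $\CC\{x,y,z\}$. Let $\GG=\bigcup_r\GG_r$. By proposition~\ref{spinor}, we have maps
\begin{equation}\label{roof}
\Psi^{\ori}\longleftarrow\GG\longrightarrow S.
\end{equation}
The first sends $\xi$ to the ideal generated by $\xi_1$, oriented by the class of $\xi_3$. The second is evaluation at the origin of $\CC^3$. Both maps are pointed, and both are $\CC^*$-equivariant, where $\CC^*$ acts on $\Psi^{\ori}$ by scaling the orientation.

\begin{prop}\label{orgerms}
Both maps in equation~\ref{roof} are weak equivalences.
\end{prop}

\begin{pf}
Let $\EE$ be the sheaf of triples $(I,o,f)$, where $(I,o)\in\Psi^{\ori}$ and $f=(f_1,f_2,\dots)$ is a finitely supported sequence of generators of $I$. The first map factors as $\GG\to\EE\to\Psi^{\ori}$. By proposition~\ref{spinor}, a lift of $(I,o,f)$ to $\GG$ is the same thing as a Koszul cocycle that represents $o$. Thus $\GG\to\EE$ is surjective on stalks and has convex fibres, so it is a weak equivalence.

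Next we apply lemma~\ref{choices} to $\EE\to\Psi^{\ori}$. Let $\alpha$ and $\alpha'$ be the linear operators on finitely supported sequences that move the $i$th entry to positions $2i$ and $2i+1$ respectively. For every $s$, the operators $(1-s)+s\alpha$ and $(1-s)+s\alpha'$ are injective, so they preserve the span of the entries. If $f$ and $f'$ both generate $I$, then so does $(1-s)\alpha f+s\alpha'f'$. This gives the required chain of homotopies from $f$ to $\alpha f$ to $\alpha'f'$ to $f'$.

For the second map, fix $r$. Let $J^n$ be the manifold of $n$-jets of holomorphic maps $(\CC^3,0)\to S_r$. It is homotopy equivalent to $S_r$. The condition that $\xi_1$ has colength at most $n$ depends only on the $n$-jet, and defines an open set $U_n\subset J^n$. The sheaf $\GG_r$ is the increasing union of the sheaves $\GG_{r,n}$ of $\mathcal R$-points whose jets lie in $U_n$.

Consider an open subset of $U_n$ that lies over a coordinate chart of $S_r$. Its preimage in $\GG_{r,n}$ is its product with a sheaf of vector spaces, namely the Taylor remainders. By descent, $\GG_{r,n}\to U_n$ is a weak equivalence.

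The translates by $e^\beta$ of the chart of equation~\ref{chart} cover $S_r$. Over each of them, $J^n\setminus U_n$ is the product of $\Sigma_{n+1}\subset\Sk_n$ with the space of jets of the unit $u$. By lemma~\ref{cone}, its codimension tends to infinity with $n$. Hence so does the connectivity of $U_n\to S_r$. Passing to the limit in $n$, and then in $r$, completes the proof.
\end{pf}

\subsection*{Unoriented germs}

\begin{prop}\label{ungerms}
There is a weak equivalence $Y\simeq|\Psi^{\un}|$.
\end{prop}

\begin{pf}
By proposition~\ref{orgerms}, $Y$ is the reduced Borel construction of $|\Psi^{\ori}|$. Forgetting the orientation thus defines a map $Y\to|\Psi^{\un}|$. Both spaces are simply connected by lemma~\ref{cells}, so it is enough to show that this map is a homology equivalence. It respects the filtrations by length, and both filtrations begin with a point.

For $n\geq1$, the group $\CC^*$ acts freely on $\Gor_n^{\ori}$. The quotient $\overline G$ is an open subset of a projective bundle over $\Gor_n$. Let $P\subset\Gor_n$ be the locus supported at the origin, and let $\overline P\subset\overline G$ be its preimage. By lemma~\ref{cells}, the map on the $n$th step of the filtration is
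$$
H_i(\overline G,\overline G\setminus\overline P)\to H_i(\Gor_n,\Gor_n\setminus P).
$$
The map $\overline G\to\Gor_n$ is a submersion of complex manifolds. Duality therefore identifies this homomorphism with integration along the fibres,
$$
H_c^{8n-2-i}(\overline P)\to H_c^{6n-i}(P).
$$
If $Z\in P$, then $\OO_Z$ is local, and the orientations of $Z$ form the complement of a hyperplane in $\omega_Z$. The fibres of $\overline P\to P$ are thus affine spaces of dimension $n-1$, and integration along them is an isomorphism.
\end{pf}

\subsection*{The proof of theorem~\ref{mainun}}

The reduced locus in $\Gor_n$ has the symmetric group as its fundamental group, and this surjects onto $\pi_1(\Gor_n)$. The family of ideals $(x^2-\epsilon,y,z)$, together with $n-2$ fixed points, shows that a transposition maps to the identity. So $\Gor_n$ is simply connected.

By propositions \ref{scan} and \ref{ungerms}, there is a homology equivalence from the telescope of the $\Gor_n$ to a component of $\Omega^6Y$. This component has abelian fundamental group and vanishing $H_1$, so it too is simply connected. Proposition~\ref{stability} and the relative Hurewicz theorem now give the first statement of the theorem.

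It remains to compute the rational homotopy groups of $Y$. The rational cohomology of $S\simeq Spin/SU$ is a polynomial ring on generators of degrees $6,10,14,\dots$. These classes extend to the Borel construction, since the spectral sequence is concentrated in even degrees. We may choose the extensions to vanish on the section $B\CC^*$. Put
$$
K=\prod_{k\geq1}K(\QQ,4k+2),\qquad B=B\CC^*.
$$
Then $Y$ is rationally equivalent to the homotopy pushout of $K\times B\leftarrow B\to *$.

This pushout maps to $K$, and the map has a section. The homotopy fibre is the homotopy pushout of $B\leftarrow\Omega K\times B\to\Omega K$, which is $\Sigma(\Omega K\wedge B)$. So rationally,
$$
\Omega Y\simeq\Omega K\times\Omega\Sigma(\Omega K\wedge B).
$$
The Poincar\'e series of $\Omega K$ is $Q(t)$. By the Bott--Samelson theorem, that of $\Omega Y$ is
$$
Q(t)\left(1-(Q(t)-1)\frac{t^2}{1-t^2}\right)^{-1}=\frac{(1-t^2)Q(t)}{1-t^2Q(t)}.
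$$
The Milnor--Moore theorem \cite{fht} gives $a_d=\dim\pi_d(\Omega Y)\otimes\QQ$. The rational cohomology of a connected loop space of finite type is free on the duals of its rational homotopy groups, and $\pi_i(\Omega^6Y)=\pi_{i+5}(\Omega Y)$. This proves the second statement. \hfill$\blacksquare$

\subsection*{The proof of theorem~\ref{mainor}}

By Bott periodicity \cite{bot},
$$
\Omega^6S\simeq\Omega^6(SO/U)\simeq\ZZ\times BO.
$$
Propositions \ref{stability}, \ref{scan} and \ref{orgerms} therefore show that $X_n=\Gor_n^{\ori}$ has the homology of $BO$ in degrees at most $\rho(n)$. We must show that $\tau_n$ realizes this isomorphism.

Let $L$ be the bundle on $S_r$ with fibre $L_\xi$. Increasing $r$ changes it only by a trivial summand, so it has Chern characters $\ch_j(L)\in H^{2j}(S;\QQ)$ for $j>0$. For $k\geq1$, let $\kappa_k\in H^{4k}(\Omega^6S;\QQ)$ be the six-fold cohomology suspension of $\ch_{2k+3}(L)$.

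\begin{lemma}\label{grr}
We have $\sigma_n^*\kappa_k=\pm\ch_{2k}(V)$. On a generator of $\pi_{4k}$ of any component of $\Omega^6S$, the class $\kappa_k$ takes the value $\pm1$ if $k$ is even, and $\pm2$ if $k$ is odd.
\end{lemma}

\begin{pf}
By Jouanolou's trick, there is an affine variety $T$ and an affine space bundle $T\to X_n$. Let $\mathcal Z\subset U=T\times\AAA^3$ be the universal subscheme. Choose generators $f_1,\dots,f_r$ of its ideal, and a Koszul cocycle $\eta$ that represents its orientation. The local solutions given by proposition~\ref{spinor} are unique, so they glue to a map $\xi:U\to S_r$ with $\xi_1=f$ and $\xi_3=\eta$.

The germs of $\xi$ lift the adjoint of the scanning map to $\GG$. Under the equivalences of equation~\ref{roof}, this adjoint is therefore the map of pairs
$$
\xi:(U,U\setminus\mathcal Z)\to(S,S^\circ),\qquad S^\circ=\{\xi_1\neq0\}.
$$
Here $S^\circ$ is contractible, because $S^\circ\cap S_r$ is a vector bundle over $\CC^r\setminus\{0\}$. On $S_r$ there is a complex
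$$
0\to\OO\xrightarrow{\xi_1}L\to F\otimes\OO\xrightarrow{\xi_1}\OO\to0,
$$
whose middle map is the projection. It is invariant under the translations $e^\beta$, and on the chart of equation~\ref{chart} it is the complex of theorem~\ref{be}. Hence it is exact on $S^\circ$, and its pull-back resolves $\OO_{\mathcal Z}$. In positive degrees its Chern character is $\ch(L)$. The Riemann--Roch theorem \cite{bfm} for the finite map $\mathcal Z\to T$ says that the integral of $\xi^*\ch_{2k+3}(L)$ over the fibres $\AAA^3$ is $\ch_{2k}(V)$. This is the first claim.

For the second claim, put $j=4k+6$ and consider the exact sequence
$$
\pi_j(SO/U)\to\pi_j(BU)\to\pi_j(BSO)\to\pi_{j-1}(SO/U)=0.
$$
The first two groups are infinite cyclic, and the first map classifies $L$. The third group is zero for even $k$ and has order two for odd $k$. Finally, the Chern character takes the value $\pm1$ on a generator of $\pi_j(BU)$.
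\end{pf}

Stabilization adds a trivial line to $V$, so the maps $\tau_n$ assemble to a map $\tau:X_\infty\to BO$. By proposition~\ref{stability}, it suffices to show that $\tau$ is a homology equivalence.

Fix $d\geq3$, and choose $n$ with $\rho(n)\geq d$. Let $\sigma:X_\infty\to\Omega'$ be the homology equivalence that extends $\sigma_n$, where $\Omega'\simeq BO$ is a component of $\Omega^6S$. Since $BO$ is a simple space, obstruction theory gives a map $g:\Omega'\to BO$ with $\tau\simeq g\sigma$. We claim that $g$ is an isomorphism on $\pi_i$ for all $i\leq d$. There are three cases in which the groups are non-zero.

\begin{itemize}
\item[case 1:] $i=4k$. By lemma~\ref{grr}, the class $\ch_{2k}$ of the complexified universal bundle pulls back under $g$ to $\pm\kappa_k$. On a generator of $\pi_{4k}(BO)$, this class takes the value $\pm1$ for even $k$ and $\pm2$ for odd $k$. These are also the values of $\kappa_k$, so $g$ sends a generator to a generator.

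\item[case 2:] $i=8k+1$ or $8k+2$, with $k\geq1$. These groups are generated by the composites of a generator of $\pi_{8k}$ with the stable Hopf map and its square. The claim follows from case 1.

\item[case 3:] $i=1$ or $2$. Fix $n$ distinct points, and let the orientations of two of them run independently around the unit circle. Over the resulting torus, $V$ is the sum of a trivial bundle and two M\"obius bundles, one from each factor. There we have $w_1\neq0$, $w_1^2=0$ and $w_2\neq0$. Identifying $\Omega'$ with $BO$, we conclude that $g^*w_1=w_1$, and that $g^*w_2$ is $w_2$ or $w_2+w_1^2$. Hence $g$ is non-zero on $\pi_1$ and on $\pi_2$, both of which have order two.
\end{itemize}

It follows that $g$, and therefore $\tau$, induces an isomorphism on $H_i$ for $i<d$. Since $d$ was arbitrary, the theorem is proved. \hfill$\blacksquare$

\end{document}
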